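\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\lcm}{lcm}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\NN}{\mathbb Z_{\geq0}}

\title{The Number of Approximations to $\pi$ with Exponent $2+\varepsilon$
Is $O(\varepsilon^{-2}\log(1/\varepsilon))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q_n$ be the denominators of the convergents of $\pi$, and write
$q_{n+1}=q_n^{1+\varepsilon_n}$. We prove that
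\[
 \sum_{n\in I}\varepsilon_n^2\leq C\log(1+|I|)
\]
for every finite set $I$ of positive integers, with an effectively
computable absolute constant $C$. Hence only
$O(\varepsilon^{-2}\log(2/\varepsilon))$ reduced fractions satisfy
$|\pi-p/q|<q^{-2-\varepsilon}$, and $\log\log q_n\ll\sqrt{n\log n}$.
This sharpens the recent theorem $\mu(\pi)=2$, which says that
$\varepsilon_n\to0$. The proof is elementary and does not use that theorem.
The result limits the number of exceptional fractions; it gives no bound for
their size.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:introduction}

The irrationality measure $\mu(\xi)$ of a real irrational $\xi$ is the
supremum of the exponents $\nu$ such that $|\xi-p/q|<q^{-\nu}$ has
infinitely many rational solutions. It is always at least $2$. The first
finite bound for $\pi$ is due to Mahler \cite{mahler}, who showed that
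\begin{equation}\label{eq:mahler}
 \left|\pi-\frac pq\right|>q^{-42}
 \qquad\text{for all integers $p$ and $q\geq2$}.
\end{equation}
Integral constructions of Hata \cite{hata}, Salikhov \cite{salikhov}, and
Zeilberger and Zudilin \cite{zz} led to Bai's estimate
$\mu(\pi)<7.101862832357$ \cite{bai}, and Moor and Rieck \cite{moor-rieck}
have since reached $6.0446$. By a different and ineffective method, a
preprint of OpenAI \cite{openai} proves
\[
 \mu(\pi)=2.
\]
That method has been carried over to logarithms of rational numbers
\cite{ljz} and to a Ridout theorem for $\pi$ \cite{yu}. The exponent itself
can no longer be lowered. We study how many fractions exceed it, and by how
much.

Let $p_n/q_n$ be the convergents of $\pi$, with $q_0=1$ and $q_1=7$. For
$n\geq1$ define $\varepsilon_n>0$ by $q_{n+1}=q_n^{1+\varepsilon_n}$, so that
\begin{equation}\label{eq:excess}
 \tfrac12q_n^{-2-\varepsilon_n}<\left|\pi-\frac{p_n}{q_n}\right|
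 <q_n^{-2-\varepsilon_n}.
\end{equation}
Bai's theorem says that $\limsup\varepsilon_n<5.101862832357$, and the
theorem of \cite{openai} says that $\varepsilon_n\to0$. Our main result is
that this sequence is square-summable up to a logarithm. Throughout the
paper, constants implied by $O$ and $\ll$ are absolute and effectively
computable.

\begin{theorem}[Square-sum bound]\label{thm:main}
Let $I$ be a finite set of positive integers, and let $k\leq|I|$ be the
number of distinct values taken by $\lfloor\log\log q_n\rfloor$ for
$n\in I$. Then
\[
 \sum_{n\in I}\varepsilon_n^2\ll\log(1+k).
\]
\end{theorem}

\begin{theorem}[Number of exceptions]\label{thm:count}
For $0<\varepsilon\leq1$, the number of reduced fractions $p/q$ with
\begin{equation}\label{eq:exception}
 \left|\pi-\frac pq\right|<q^{-2-\varepsilon}
\end{equation}
is $O(\varepsilon^{-2}\log(2/\varepsilon))$. In particular, $\mu(\pi)=2$.
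\end{theorem}

\begin{corollary}\label{cor:consequences}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The series $\sum_n\varepsilon_n^s$ converges for every $s>2$.
\item For $Q\geq100$, one has
$\sum_{n\geq1,\,q_n\leq Q}\varepsilon_n^2\ll\log\log\log Q$.
\item For $n\geq2$, one has $\log\log q_n\ll\sqrt{n\log n}$.
\item Let $0<\theta<1/2$. If
$|\pi-p/q|<q^{-2-(\log\log q)^{-\theta}}$ has infinitely many reduced
solutions, with denominators $3\leq Q_1\leq Q_2\leq\cdots$, then
$\limsup_j\log Q_{j+1}/\log Q_j=\infty$.
\end{enumerate}
\end{corollary}

The equality $\mu(\pi)=2$ alone gives only $\log\log q_n=o(n)$. For
algebraic numbers, results of this kind go back to Davenport and Roth
\cite{davenport-roth}, and (iv) is modelled on the Cugiani--Mahler theorem;
see \cite{bvdp}. For a fixed algebraic number, Evertse's bound for the
number of solutions in Roth's theorem has order
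$\varepsilon^{-3}\log(2/\varepsilon)$ \cite[Theorem~1.1]{evertse}, and
Adamczewski and Bugeaud \cite[Theorem~4.1]{ab} obtain the exponent
$2/3+o(1)$ in place of the $1/2$ in (iii).

The form of our matrix comes from \cite{openai}; see also the account in
\cite[Section~2]{yu}. So do the truncated logarithms and the idea of
expanding the rows along the curve $(e^z,z,\ldots,z)$. The comparison of two
estimates for an interpolation determinant is Laurent's method
\cite{laurent}. The interpolation theorem of \cite{openai}, however, needs
approximations of widely separated heights, whereas Theorem~\ref{thm:main}
must take account of consecutive convergents. We replace that theorem by a
construction with three steps.
\begin{enumerate}
\item The variables are arranged in blocks in which the order of vanishing
in each variable equals the degree in the next. Interpolation in a block
then reduces to one variable.
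\item A $\fp$-adic triangularity argument joins the blocks.
\item Half of the variables carry generic approximations of very large
height. They cost exactly as much as good approximations of that height
would gain, and the incommensurability of $\log2$ and $\log3$ forces this
cost to vanish on average.
\end{enumerate}
Besides Mahler's inequality \eqref{eq:mahler}, we use only standard facts
about continued fractions, Bertrand's postulate, and Chebyshev's estimate
$\lcm(1,\ldots,n)\leq e^{2n}$.

Section~\ref{sec:arithmetic} defines the matrix and clears its denominators.
Section~\ref{sec:rank} produces a nonzero minor, and
Section~\ref{sec:analytic} bounds it from above. The theorems are deduced in
Section~\ref{sec:measure}.

Two limitations should be noted. First, we do not bound the largest solution
of \eqref{eq:exception}, so the explicit inequalities in \cite{moor-rieck}
are not superseded. Second, we do not prove that $\sum\varepsilon_n^2$
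converges; see Remark~\ref{rem:log}. One expects much more, namely
$\varepsilon_n=O(n^{-1}\log n)$, as for almost every real number.

\section{The interpolation matrix and its arithmetic}\label{sec:arithmetic}

\subsection{The depth function}

Put $w_n=\log q_n$, so that $w_0=0$, and define
\begin{equation}\label{eq:depth}
 f(x)=e^{-x}\min_{n\geq0}|e^x-w_n|\qquad(x\in\mathbb R).
\end{equation}
Then $0\leq f\leq1$, and $f$ vanishes at each $\log w_n$ with $n\geq1$. Away
from a discrete set, $f'=\pm1-f$. Hence $f$ is $2$-Lipschitz. Splitting at
$e^x=(w_n+w_{n+1})/2$, we compute
\begin{equation}\label{eq:depth-integral}
 \int_{\log w_n}^{\log w_{n+1}}f(x)\,dx
 =\log\frac{(w_n+w_{n+1})^2}{4w_nw_{n+1}}
 =\log\left(1+\frac{\varepsilon_n^2}{4(1+\varepsilon_n)}\right).
\end{equation}

\begin{lemma}[Two approximations at each scale]\label{lem:two-vectors}
Let $v\geq w_1$ and $\varphi=f(\log v)$. There are linearly independent
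pairs of positive integers $(q,p)$ and $(q',p')$ such that
\[
 q\leq e^{(1-\varphi)v},\quad |q\pi-p|\leq e^{-(1+\varphi)v},
 \qquad
 q'\leq e^{(1+\varphi)v},\quad |q'\pi-p'|\leq e^{-(1-\varphi)v}.
\]
\end{lemma}

\begin{proof}
Let $w_n\leq v<w_{n+1}$, so that $\varphi v=\min(v-w_n,w_{n+1}-v)$. Take
$(q,p)=(q_n,p_n)$. Take $(q',p')=(q_{n-1},p_{n-1})$ if $\varphi v=v-w_n$,
and $(q',p')=(q_{n+1},p_{n+1})$ otherwise. All four bounds follow from
$|q_l\pi-p_l|<e^{-w_{l+1}}$.
\end{proof}

Sections~\ref{sec:arithmetic}--\ref{sec:analytic} are devoted to the
following inequality.

\begin{proposition}[Comparison of depths]\label{prop:comparison}
Let $\fp$ be a prime and $r\geq1$ an integer. Put $\lambda=\log\fp$ and
$\Lambda=r\lambda$, and assume $\Lambda\geq7$. Let $x_1,\ldots,x_r$ satisfy
\begin{equation}\label{eq:gaps}
 x_1\geq10\log\Lambda,\qquad
 x_{b+1}\geq x_b+\lambda+10\log\Lambda\quad(1\leq b<r).
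\end{equation}
Then, for every sufficiently large $x_*$,
\[
 \sum_{b=1}^r\int_{x_b}^{x_b+\lambda}f(x)\,dx
 \leq\int_{x_*}^{x_*+\Lambda}f(x)\,dx+O(\log\Lambda).
\]
\end{proposition}

Until the end of Section~\ref{sec:analytic} we fix $\fp,r,x_1,\ldots,x_r$,
and we take $x_*$ large in terms of them.

\subsection{Parameters, rows and columns}

Put
\[
 K=\fp^r=e^\Lambda,\qquad m=r^2\lceil\lambda^2\rceil,\qquad D=2m,
 \qquad\delta=\Lambda/m,\qquad\Gamma=\Lambda^{10}.
\]
Since $\lambda\geq\log2$ and $\Lambda\geq7$,
\begin{equation}\label{eq:parameters}
 2\Lambda^2\leq D\leq7\Lambda^2\leq\Lambda^3\leq K,\qquad
 2r^2\leq D,\qquad D\delta=2\Lambda,\qquad D\delta^2\leq2,\qquad
 D^3\leq\Gamma.
\end{equation}
Cut each of the intervals $[x_b,x_b+\lambda]$ and $[x_*,x_*+\Lambda]$ into
pieces of length $\delta$. There are $D$ pieces in all. Let
$\log v_1<\cdots<\log v_D$ be their left endpoints, and put
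$v'_k=e^\delta v_k$. The indices belonging to $[x_b,x_b+\lambda]$ form the
$b$th \emph{near block}; together the near blocks contain the indices
$k\leq m$. The indices $k>m$ form the \emph{far block}. Set
\begin{equation}\label{eq:sizes}
 H=D^3Ke^{x_*},\quad H'=\left(1-\frac3{D^2}\right)H,\quad
 \tau=\frac HD,\quad S=\left\lfloor\frac\tau\Lambda\right\rfloor,\quad
 N=\left\lceil\frac S{K-2}\right\rceil.
\end{equation}
Then $\Gamma\leq v_k<v'_k\leq H/D^3$ for every $k$.

We use variables $Y,X_1,\ldots,X_D$ and $t,u_1,\ldots,u_D$. The
\emph{degree} of $Y^hX^\alpha$ is $v\cdot\alpha$, and the \emph{weight} of
$t^su^\beta$ is $v'\cdot\beta$. In a polynomial ring in any of the $u_k$,
the ideal spanned by the monomials of weight greater than $c$ is written
$\fa_c$.

Let $\ell(t)=\log(1+t)$. For $k>m$ put $\ell_k=\ell$. For $k\leq m$ let
$\ell_k$ be the Taylor polynomial of $\ell$ of order
$\lfloor v_k/\Lambda\rfloor$. Given integer pairs $(Q_k,P_k)$, the $j$th
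\emph{evaluation} is the substitution
\begin{equation}\label{eq:evaluation}
 Y=1+t,\qquad X_k=Q_k\ell_k(t)+2ijP_k+u_k\quad(1\leq k\leq D).
\end{equation}
The rows and columns of the matrix $\mathcal M$ are indexed by tuples of
nonnegative integers:
\[
 \text{rows }(j,s,\beta):\ j<K,\ s<S,\ v'\cdot\beta\leq H';
 \qquad
 \text{columns }(h,\alpha):\ h<N,\ v\cdot\alpha\leq H.
\]
The entry is the coefficient of $t^su^\beta$ in the $j$th evaluation of
$Y^hX^\alpha$. It is zero unless $\beta\leq\alpha$ coordinatewise, and then
it equals
\begin{equation}\label{eq:entry}
 [t^s]\,(1+t)^h\prod_{k=1}^D\binom{\alpha_k}{\beta_k}
 \bigl(Q_k\ell_k(t)+2ijP_k\bigr)^{\alpha_k-\beta_k}.
\end{equation}
Let $M$ be the number of rows. For an $M\times M$ minor, $\bar\alpha$ denotes
the mean of $\alpha$ over its columns and $\bar\beta$ the mean of $\beta$
over the rows.

The matrix is so nearly square that these means hardly depend on the minor.

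\begin{lemma}[Counts and means]\label{lem:means}
Let $W=H^D/(D!\,v_1\cdots v_D)$. Then $M\geq SW/(2K)$. If $|c_k|\leq3v_k$ for
all $k$, then every $M\times M$ minor satisfies
\[
 c\cdot\bar\alpha=\tau\sum_{k=1}^D\frac{c_k}{v_k}+O(\tau),\qquad
 c\cdot\bar\beta=(1-\delta)\tau\sum_{k=1}^D\frac{c_k}{v_k}+O(\tau).
\]
\end{lemma}

\begin{proof}
For $H/2\leq T\leq H$, the simplex
$\Sigma_T=\{y\in\mathbb R_{\geq0}^D:v\cdot y\leq T\}$ has volume $(T/H)^DW$,
and its barycentre has coordinates $T/((D+1)v_k)$. The cubes
$\gamma+[0,1)^D$ attached to its lattice points cover $\Sigma_T$ and lie in
$\Sigma_{T+H/D^2}$. So the number of lattice points is at least the volume,
and at most $1+O(1/D)$ times the volume. The function $c\cdot y$ is bounded
by $6H$ on the cubes and varies by at most $3H/D^2$ on each. Its mean over
the lattice points is therefore
\[
 \frac T{D+1}\sum_k\frac{c_k}{v_k}+O(H/D).
\]
Take $T=H$ for the columns and $T=e^{-\delta}H'$ for the rows. We have
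$e^{-D\delta}=K^{-2}$, $(H'/H)^D\geq1-3/D$ and $N=(1+O(1/D))S/K$. Thus
$M\geq(1-3/D)SW/K$, while there are $(1+O(1/D))SW/K$ columns. A minor omits
a proportion $O(1/D)$ of the columns, which changes the mean of
$c\cdot\alpha$ by $O(H/D)$. Finally, \eqref{eq:parameters} gives
\[
 \frac H{D+1}=\tau\bigl(1+O(1/D)\bigr),\qquad
 \frac{e^{-\delta}H'}{D+1}=\tau\bigl(1-\delta+O(1/D)\bigr),
\]
and $\sum|c_k|/v_k\leq3D$.
\end{proof}

\subsection{Clearing the denominators}

\begin{proposition}[Arithmetic bound]\label{prop:lower}
Every nonzero $M\times M$ minor $\Delta$ of $\mathcal M$ satisfies
$\log|\Delta|\geq-O(\tau M)$.
\end{proposition}

\begin{proof}
For $k\leq m$ let $d_k=\lcm(1,\ldots,\lfloor v_k/\Lambda\rfloor)$. Then
$d_k\ell_k\in\mathbb Z[t]$ and $\log d_k\leq2v_k/\Lambda$.

In every column $\sum_{k>m}\alpha_k\leq He^{-x_*}=D^3K$. So the far factors
in \eqref{eq:entry} form a polynomial in $\ell$ over $\mathbb Z[i]$ involving
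only powers $\ell^l$ with $l\leq D^3K$. For $s<S$, the coefficient of $t^s$
in $\ell^l$ is a sum of terms $\pm1/(n_1\cdots n_l)$ with
$n_1+\cdots+n_l=s$. The $a$th largest of the $n$'s is at most $S/a$. Hence
these coefficients have the common denominator
\[
 d_0=\prod_{a=1}^{D^3K}\lcm(1,\ldots,\lfloor S/a\rfloor),\qquad
 \log d_0\leq2S\bigl(1+\log(D^3K)\bigr)=O(\tau),
\]
where an empty least common multiple is $1$.

Multiply column $(h,\alpha)$ by $d_0\prod_{k=1}^md_k^{\alpha_k}$, and divide
row $(j,s,\beta)$ by $\prod_{k=1}^md_k^{\beta_k}$. All entries become
Gaussian integers. Put $c_k=\Lambda\log d_k$ for $k\leq m$ and $c_k=0$ for
$k>m$. A nonzero Gaussian integer has modulus at least $1$, so
Lemma~\ref{lem:means} gives
\[
 -\frac{\log|\Delta|}M
 \leq\log d_0+\frac{c\cdot(\bar\alpha-\bar\beta)}\Lambda
 \leq\frac{2m\delta\tau}\Lambda+O(\tau)=O(\tau).\qedhere
\]
\end{proof}

\section{The nonvanishing minor}\label{sec:rank}

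We first show that $\mathcal M$ has rank $M$ when the far pairs
$(Q_k,P_k)$ are all equal to $(1,0)$. The near variables then separate the
$K$ evaluations, and the far variables supply the powers of $t$. Afterwards
we replace $(1,0)$ by approximations to $\pi$.

\subsection{Interpolation in one block}

The first lemma is a Wronskian argument of the classical kind; compare
\cite{dyson}.

\begin{lemma}[One variable]\label{lem:wronskian}
Let $N,S,L,B$ be positive integers with $N,L\geq B$ and
$(N-B)(L-B)\geq B(S+B)$. Then the series $e^{hz}(z+y)^l$ with $0\leq h<N$
and $0\leq l<L$ span $\mathbb C[[z,y]]/(z^S,y^B)$.
\end{lemma}

\begin{proof}
Otherwise a nonzero linear functional kills them all. It has the form
$F\mapsto(G(\partial_z,\partial_y)F)(0,0)$, where $G$ has degree less than
$S$ in the first variable and less than $B$ in the second. Applying it to
$e^{hz+\zeta(z+y)}$ shows that $\zeta^L$ divides $G(h+\zeta,\zeta)$ for
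$0\leq h<N$.

Put $\widetilde G(x,h)=G(x,x-h)$. Its coefficients as a polynomial in $h$
span a nonzero space $\mathcal W\subset\mathbb C[x]$ of dimension at most
$B$, made up of polynomials of degree less than $S+B$. The Wronskian of a
basis of $\mathcal W$ is nonzero and has degree less than $B(S+B)$. For at
least $N-B+1$ of our values of $h$, the element $\widetilde G(\cdot,h)$ of
$\mathcal W$ is nonzero. It vanishes to order at least $L$ at $x=h$, so the
Wronskian vanishes there to order at least $L-B+1$. This is too many zeros.
\end{proof}

Consider a single block, and number its indices $1,\ldots,g$ for the moment.
Then $v'_k=v_{k+1}$ for $k<g$. Put $V=v'_g$. The ratio $\kappa=V/v_1$ equals
$\fp$ for a near block and $K$ for the far block. Define
\begin{equation}\label{eq:y-coordinates}
 y_k=u_k-u_{k+1}\quad(k<g),\qquad y_g=u_g,
\end{equation}
so that $u_k=y_k+\cdots+y_g$. The weights increase with $k$. Therefore
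$\fa_c$ is also spanned by the monomials $y^\beta$ with $v'\cdot\beta>c$,
over any coefficient ring. We write $\one=(1,\ldots,1)$, and
$\mathbb Z_{(\fp)}$ for the ring of rationals with denominator prime to
$\fp$.

\begin{lemma}[One block]\label{lem:block}
Let $X$ and $u$ denote the variables of one block, and let $c\geq0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For a near block, $F\mapsto(F(a\one+u))_{0\leq a<\fp}$ maps the
polynomials in $\mathbb Z_{(\fp)}[X]$ of degree at most $c+V$ onto
$(\mathbb Z_{(\fp)}[u]/\fa_c)^{\fp}$.
\item For the far block and $c\leq H$, the map
$F\mapsto F(1+t,\ell(t)\one+u)$ sends the span of the $Y^hX^\alpha$ with
$h<N$ and $v\cdot\alpha\leq c+V$ onto $\mathbb C[t,u]/(t^S,\fa_c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\gamma\in\NN^{g-1}$ with $c_\gamma=\sum_{k<g}v'_k\gamma_k\leq c$, and
put $B=\lfloor(c-c_\gamma)/V\rfloor+1$. As $\gamma$ varies, the monomials
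$y^\gamma y_g^l$ with $l<B$ form a basis modulo $\fa_c$. Consider
\[
 F=G\prod_{k<g}(X_k-X_{k+1})^{\gamma_k},
\]
where $G$ is a combination of the $X_1^l$ with $l<\kappa B$ in case (i), and
of the $Y^hX_1^l$ with $h<N$ and $l<\kappa B$ in case (ii). Since
$X_k-X_{k+1}$ has degree $v_{k+1}=v'_k$, the degree of $F$ is at most
$c_\gamma+BV\leq c+V$.

In both cases $X_k-X_{k+1}$ is mapped to $y_k$, and
$u_1=y_g+(y_1+\cdots+y_{g-1})$. So the image of $F$ is $y^\gamma$ times the
image of $G$ with $u_1$ replaced by $y_g$, plus multiples of monomials
$y^{\gamma'}$ with $|\gamma'|>|\gamma|$. By descending induction on
$|\gamma|$, it suffices to prescribe this modified image of $G$ modulo
$y_g^B$.

In case (i) we must prescribe $G$ modulo $(X_1-a)^B$ for $0\leq a<\fp$.
These polynomials are pairwise comaximal over $\mathbb Z_{(\fp)}$, and their
product is monic of degree $\fp B$. The Chinese remainder theorem applies.

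In case (ii) use Lemma~\ref{lem:wronskian} with $z=\ell(t)$ and $L=KB$. Here
$B\leq H/V+1=D^3+1$. For large $x_*$ we have $N\geq B$ and
$N(K-1)-S\geq S/(K-2)\geq KB$, which is the required inequality.
\end{proof}

\subsection{Joining the near blocks}

The $b$th block will detect the $b$th digit of $j$ in base $\fp$.

\begin{lemma}[All near blocks]\label{lem:near}
Let $0\leq c\leq H'$. The map $F\mapsto(F(j\one+u))_{0\leq j<K}$ sends the
polynomials in $\mathbb C[X_1,\ldots,X_m]$ of degree at most $c+2H/D^2$ onto
$(\mathbb C[u_1,\ldots,u_m]/\fa_c)^K$.
\end{lemma}

\begin{proof}
A superscript $(b)$ denotes the part of a vector in the $b$th block. Put
$V_b=e^{x_b+\lambda}$. Rescaling the $u_k$ preserves $\fa_c$, so we may use
the substitutions $X^{(b)}=j\one+\fp^{b-1}u^{(b)}$ instead. Extend the
$\fp$-adic valuation $\nu$ to $\mathbb Q[u_1,\ldots,u_m]$ by
\[
 \nu\Bigl(\sum_\beta a_\beta u^\beta\Bigr)
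 =\min_\beta\Bigl(\nu(a_\beta)+\sum_k\omega_k\beta_k\Bigr),\qquad
 \omega_k=\frac{v'_k}{2V_b}\quad(k\text{ in block }b).
\]
Within each block the $\omega_k$ increase strictly, and the last is $1/2$.

Fix $j_0$ with $0\leq j_0<K$, and $\beta$ with $v'\cdot\beta\leq c$. Let
$U_b$ be the part of the monomial $u^\beta$ in block $b$, and let $c_b$ be
its weight, so that $\nu(U_b)=c_b/(2V_b)$. Put $E=2rH/\Gamma$.
Lemma~\ref{lem:block}(i) gives $F_b\in\mathbb Z_{(\fp)}[X^{(b)}]$ of degree at
most $c_b+E+V_b$ such that, modulo $\fa_{c_b+E}$,
\[
 F_b(u^{(b)})\equiv y^{\beta^{(b)}},\qquad
 F_b(a\one+u^{(b)})\equiv0\quad(1\leq a<\fp).
\]
Translating $u^{(b)}$ by $\fp z\one$, with $z\in\mathbb Z$, fixes $y_k$ for
$k<g$ and adds $\fp z$ to $y_g$. After this translation each $y_k$ equals
$u_k$ plus terms of larger valuation. In particular, the translated elements
of $\fa_{c_b+E}$ have valuation greater than $(c_b+E)/(2V_b)$. Hence, for
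every integer $n$,
\begin{equation}\label{eq:digit}
 \begin{aligned}
 \nu\bigl(F_b(n\one+u^{(b)})-U_b\bigr)&>\nu(U_b)
   &&\text{if }\fp\mid n,\\
 \nu\bigl(F_b(n\one+u^{(b)})\bigr)&>\nu(U_b)+\frac{rH}{\Gamma V_b}
   &&\text{if }\fp\nmid n.
 \end{aligned}
\end{equation}

Now define
\[
 F_{j_0,\beta}=\prod_{b=1}^rF_b\bigl(\fp^{1-b}(X^{(b)}-j_0\one)\bigr).
\]
By \eqref{eq:parameters}, $rE\leq H/D^2$, and also $\sum_bV_b\leq H/D^2$.
Thus its degree is at most $c+2H/D^2\leq H$. Under the $j$th substitution,
the $b$th factor becomes $F_b(n_b\one+u^{(b)})$ with
$n_b=\fp^{1-b}(j-j_0)$. If $j=j_0$, then \eqref{eq:digit} shows that the
product is $u^\beta$ plus terms of larger valuation.

Suppose $j\neq j_0$, and let $b=1+\nu(j-j_0)\leq r$. Each factor with index
$b'<b$ has valuation $\nu(U_{b'})$. The $b$th factor falls under the second
line of \eqref{eq:digit}. By \eqref{eq:gaps}, all indices in later blocks
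have $v_k\geq\Gamma V_b$. So the product of the later factors has ordinary
total degree at most $H/(\Gamma V_b)$, and its arguments have valuation at
least $-(r-1)$. Its valuation is therefore at least $-(r-1)H/(\Gamma V_b)$.
Moreover $\sum_{b'>b}\nu(U_{b'})\leq H/(2\Gamma V_b)$. The surplus in
\eqref{eq:digit} covers both amounts, and the whole product has valuation
greater than $\nu(u^\beta)$.

Form the square matrix whose entry at $((j,\beta'),(j_0,\beta))$ is the
coefficient of $u^{\beta'}$ in the $j$th substitution of $F_{j_0,\beta}$.
Its diagonal entries have valuation $0$. Every other entry has valuation
greater than $\nu(u^\beta)-\nu(u^{\beta'})$. In the expansion of the
determinant, the diagonal term thus has valuation $0$ and all other terms
have positive valuation. The matrix is invertible, and the lemma follows.
\end{proof}

\subsection{Selection of the approximations}

\begin{lemma}[Rank at a special point]\label{lem:special-rank}
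Suppose that $P_k\neq0$ for $k\leq m$ and $(Q_k,P_k)=(1,0)$ for $k>m$. Then
$\mathcal M$ has rank $M$.
\end{lemma}

\begin{proof}
The $K$ evaluations map the span of the column monomials to
$(\mathbb C[t,u]/(t^S,\fa_{H'}))^K$. We show that the image contains each
basis vector, namely $t^su^{\beta'}u^{\beta''}$ in the component $j_0$ and
zero in the others. Here $\beta'$ is supported on the near indices and
$\beta''$ on the far indices. We use descending induction on the far weight
$c''=v'\cdot\beta''$.

Put $c=H'-c''$. Apply Lemma~\ref{lem:near} and rescale the $k$th variables
by $2iP_k$. We obtain $F(X_1,\ldots,X_m)$ of degree at most $c+2H/D^2$ such
that, modulo $\fa_c$, the polynomial $F((2ijP_k+u_k)_k)$ is $u^{\beta'}$ for
$j=j_0$ and zero for the other $j$. Write
\[
 t^sF\bigl((X_k-Q_k\ell_k(t))_{k\leq m}\bigr)
 =\sum_\alpha g_\alpha(t)X^\alpha,\qquad v\cdot\alpha\leq c+2H/D^2.
\]
The evaluations of $Y$ and of the far variables do not depend on $j$. By
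Lemma~\ref{lem:block}(ii) there are polynomials $G_\alpha$ in these
variables, of degree at most $c''+H/D^3$ and with powers of $Y$ below $N$,
that evaluate to $g_\alpha(t)u^{\beta''}$ modulo $t^S$ and terms of far
weight greater than $c''$. The polynomial $\sum_\alpha G_\alpha X^\alpha$
has degree at most $H'+3H/D^2=H$. Its image is the required basis vector
plus terms of far weight greater than $c''$. Those terms lie in the image by
induction.
\end{proof}

Define
\begin{equation}\label{eq:fk}
 f_k=f(\log v_k)\quad(k\leq m),\qquad
 f_k=-f(\log v_k)-\frac1D\quad(k>m),\qquad v_k^\pm=(1\pm f_k)v_k.
\end{equation}
Note that $|v_k^\pm|\leq3v_k$.

\begin{proposition}[A nonzero minor]\label{prop:minor}
There are integers $Q_k,P_k$ with
\begin{equation}\label{eq:approximations}
 1\leq Q_k\leq e^{v_k^-},\qquad |Q_k\pi-P_k|\leq e^{-v_k^+}
 \qquad(1\leq k\leq D)
\end{equation}
for which $\mathcal M$ has a nonzero $M\times M$ minor.
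\end{proposition}

\begin{proof}
For $k\leq m$ take the pair $(q,p)$ of Lemma~\ref{lem:two-vectors} at
$v=v_k$. By Lemma~\ref{lem:special-rank}, some minor $\Delta$ is a nonzero
polynomial in the far pairs. By \eqref{eq:entry} it is homogeneous in each
far pair $(Q_k,P_k)$, of degree $M(\bar\alpha_k-\bar\beta_k)\leq MD^3K$.

For $k>m$ put
\[
 (Q_k,P_k)=(q',p')+z_k(q,p),
\]
using the two pairs of Lemma~\ref{lem:two-vectors} at $v=v_k$. They are
linearly independent, so by homogeneity $\Delta$ becomes a nonzero
polynomial in the $z_k$, of degree at most $MD^3K$ in each. It is therefore
nonzero at some integers $0\leq z_k\leq MD^3K$. Since $M\leq KS(H+1)^D$ is
bounded by a fixed power of $e^{x_*}$, we have $1+z_k\leq e^{v_k/D}$ for
large $x_*$. This gives \eqref{eq:approximations}.
\end{proof}

\section{Coefficient bounds and determinant decay}\label{sec:analytic}

\begin{proposition}[Analytic bound]\label{prop:upper}
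Under \eqref{eq:approximations}, every nonzero $M\times M$ minor $\Delta$
of $\mathcal M$ satisfies
\[
 \frac{\log|\Delta|}{\tau M}\leq-\delta\sum_{k=1}^Df_k+O(\log\Lambda).
\]
\end{proposition}

\subsection{Factorization of the matrix}

Put
\[
 z_j(t)=2\pi ij+\ell(t),\qquad
 \eta_{jk}(t)=2ij(P_k-Q_k\pi)+Q_k\bigl(\ell_k(t)-\ell(t)\bigr).
\]
Because $e^{z_j(t)}=1+t$, the $j$th evaluation of $Y^hX^\alpha$ is the value
of the entire function
\[
 e^{hz}\prod_{k=1}^D(Q_kz+\xi_k)^{\alpha_k}
 =\sum_{l,a}\mathcal C_{(l,a),(h,\alpha)}\,z^l\xi^a
\]
at $z=z_j(t)$ and $\xi_k=u_k+\eta_{jk}(t)$. Here $l\geq0$, and $a\in\NN^D$
satisfies $v\cdot a\leq H$. Thus $\mathcal M=\mathcal B\mathcal C$, where
\[
 \mathcal B_{(j,s,\beta),(l,a)}
 =[t^su^\beta]\,z_j(t)^l\prod_{k=1}^D\bigl(u_k+\eta_{jk}(t)\bigr)^{a_k}.
\]

\begin{lemma}[Entries of the factors]\label{lem:entries}
One has
\begin{align*}
 |\mathcal B_{(j,s,\beta),(l,a)}|
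 &\leq(7K)^l\exp\bigl(v^+\cdot(\beta-a)+O(\tau)\bigr),\\
 |\mathcal C_{(l,a),(h,\alpha)}|
 &\leq(20K)^{-l}\exp\bigl(v^-\cdot(\alpha-a)+O(\tau)\bigr).
\end{align*}
\end{lemma}

\begin{proof}
The ordinary degrees $|a|$ and $|\alpha|$ are at most $H/\Gamma$, and
$\Lambda H/\Gamma\leq\tau$. So any factor $K^{O(|a|+|\alpha|)}$ is
$e^{O(\tau)}$.

The entry of $\mathcal B$ vanishes unless $\beta\leq a$, and then it is the
coefficient of $t^s$ in
$z_j^l\prod_k\binom{a_k}{\beta_k}\eta_{jk}^{a_k-\beta_k}$. On the circle
$|t|=e^{-2\Lambda}$ we have $|z_j|\leq7K$ and
$|\ell_k-\ell|\leq2e^{-2v_k}$. Since $v_k^++v_k^-=2v_k$,
\eqref{eq:approximations} gives $|\eta_{jk}|\leq2Ke^{-v_k^+}$ there.
Cauchy's estimate adds the factor $e^{2\Lambda s}\leq e^{2\tau}$. This proves
the first bound.

The entry of $\mathcal C$ vanishes unless $a\leq\alpha$, and then it is the
coefficient of $z^l$ in
$e^{hz}\prod_k\binom{\alpha_k}{a_k}(Q_kz)^{\alpha_k-a_k}$. Apply Cauchy's
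estimate on $|z|=20K$, noting that $NK=O(\tau)$.
\end{proof}

\subsection{The determinant estimate}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Since $7/20<e^{-1}$, Lemma~\ref{lem:entries} shows that the product
$\mathcal B\mathcal C$ converges absolutely. Expand $\Delta$ by the
Cauchy--Binet formula, and bound each minor of $\mathcal B$ and $\mathcal C$
by the sum of its $M!$ terms. As $\log M\leq\tau$ for large $x_*$, we obtain
\begin{equation}\label{eq:cauchy-binet}
 \frac{\log|\Delta|}M\leq v^+\cdot\bar\beta+v^-\cdot\bar\alpha
 +\frac1M\log\sum_J\prod_{(l,a)\in J}e^{-l-2v\cdot a}+O(\tau),
\end{equation}
where $J$ runs over the sets of $M$ distinct pairs $(l,a)$.

Put $\rho_{l,a}=\exp(-(l+2v\cdot a)/(2\tau))$ and $Z=\sum_{l,a}\rho_{l,a}$.
Since $2\tau\geq1$,
\begin{equation}\label{eq:distinct}
 \sum_J\prod_{(l,a)\in J}\rho_{l,a}^{2\tau}
 \leq\Bigl(\sum_J\prod_{(l,a)\in J}\rho_{l,a}\Bigr)^{2\tau}
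 \leq\Bigl(\frac{Z^M}{M!}\Bigr)^{2\tau}
 \leq\Bigl(\frac{eZ}M\Bigr)^{2\tau M}.
\end{equation}
Using $(1-e^{-y})^{-1}\leq1+1/y$ and $\sum v_k\leq\tau$, we find
\[
 Z\leq(1+2\tau)\prod_{k=1}^D\Bigl(1+\frac\tau{v_k}\Bigr)
 \ll\tau\prod_{k=1}^D\frac\tau{v_k}.
\]
On the other hand, Lemma~\ref{lem:means} and Stirling's formula give
\[
 M\geq\frac S{2K}\,\frac{D^D}{D!}\prod_{k=1}^D\frac\tau{v_k}
 \gg\frac{\tau e^D}{\Lambda K\sqrt D}\prod_{k=1}^D\frac\tau{v_k}.
\]
Hence $\log(eZ/M)\leq\Lambda-D+O(\log\Lambda)$. By \eqref{eq:distinct}, the
third term on the right of \eqref{eq:cauchy-binet} is at most
$\tau(2\Lambda-2D+O(\log\Lambda))$.

For the first two terms, Lemma~\ref{lem:means} and $D\delta=2\Lambda$ give
\[
 \frac{v^+\cdot\bar\beta+v^-\cdot\bar\alpha}\tau
 =(1-\delta)\sum_k(1+f_k)+\sum_k(1-f_k)+O(1)
 =2D-2\Lambda-\delta\sum_kf_k+O(1).
\]
The terms $2D-2\Lambda$ cancel, and the proposition follows.
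\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
Apply Propositions~\ref{prop:lower} and \ref{prop:upper} to the minor of
Proposition~\ref{prop:minor}. They give
$\delta\sum_kf_k\leq O(\log\Lambda)$. Since $f$ is $2$-Lipschitz and
$D\delta^2\leq2$, the definition \eqref{eq:fk} yields
\[
 \delta\sum_{k=1}^Df_k=\sum_{b=1}^r\int_{x_b}^{x_b+\lambda}f(x)\,dx
 -\int_{x_*}^{x_*+\Lambda}f(x)\,dx+O(1).\qedhere
\]
\end{proof}

\section{From the comparison of depths to the irrationality measure}
\label{sec:measure}

\subsection{The mean depth is zero}

By \eqref{eq:mahler} and \eqref{eq:excess},
\begin{equation}\label{eq:bounded-gaps}
 \varepsilon_n<40,\qquad \log w_{n+1}-\log w_n<4\qquad(n\geq1).
\end{equation}
Define
\[
 A=\liminf_{T\to\infty}\frac1T\int_0^Tf(x)\,dx.
\]
Averaging over $x_*$ shows that
$\liminf_{x_*\to\infty}\int_{x_*}^{x_*+\Lambda}f\leq A\Lambda$. Under the
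hypotheses of Proposition~\ref{prop:comparison} we therefore have
\begin{equation}\label{eq:with-mean}
 \sum_{b=1}^r\int_{x_b}^{x_b+\lambda}f(x)\,dx\leq A\Lambda+O(\log\Lambda).
\end{equation}

\begin{lemma}\label{lem:mean-zero}
One has $A=0$.
\end{lemma}

\begin{proof}
For real $\lambda$ put $\phi_\lambda(x)=\int_x^{x+\lambda}(f(y)-A)\,dy$. For
a bounded continuous function $\phi$ put
\[
 \|\phi\|=\limsup_{T\to\infty}\frac1T\int_0^T|\phi(x)|\,dx.
\]
This is a translation-invariant seminorm.

Let $\lambda=\log\fp$ for a prime $\fp$, and let
$U=\limsup_{x\to\infty}\phi_\lambda(x)$. For every large $r$ we can choose
$x_1,\ldots,x_r$ satisfying \eqref{eq:gaps} with
$\phi_\lambda(x_b)\geq U-1/r$. Then \eqref{eq:with-mean} gives
$rU-1\leq O(\log(r\lambda))$, so $U\leq0$. Also
\[
 \liminf_{T\to\infty}\frac1T\int_0^T\phi_\lambda(x)\,dx
 =\lambda\liminf_{T\to\infty}\frac1T\int_0^T(f(x)-A)\,dx=0.
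\]
Since $|\phi_\lambda|=2\max(\phi_\lambda,0)-\phi_\lambda$, it follows that
$\|\phi_\lambda\|=0$.

We have
$\phi_{\lambda+\lambda'}(x)=\phi_\lambda(x)+\phi_{\lambda'}(x+\lambda)$ and
$|\phi_\lambda-\phi_{\lambda'}|\leq|\lambda-\lambda'|$. Hence the real
$\lambda$ with $\|\phi_\lambda\|=0$ form a closed subgroup of $\mathbb R$. It
contains $\log2$ and $\log3$, so it is all of $\mathbb R$. The Lipschitz
bound gives $|f-A-\phi_\lambda/\lambda|\leq\lambda$ for $\lambda>0$. Letting
$\lambda\to0$, we conclude that $\|f-A\|=0$.

By \eqref{eq:bounded-gaps}, the zeros of $f$ have gaps less than $4$. On the
interval of length $A/4$ after each zero, $f\leq A/2$. Thus
$\|f-A\|\geq A^2/40$, which forces $A=0$.
\end{proof}

\subsection{The square-sum bound}

\begin{proposition}\label{prop:integral}
If $\Omega\subset[0,\infty)$ is a union of $k\geq1$ intervals of length $1$,
then
\[
 \int_\Omega f(x)\,dx\ll\log(k+1).
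\]
\end{proposition}

\begin{proof}
Choose a prime $\fp$ with $(k+1)^{200}\leq\fp\leq2(k+1)^{200}$, and put
$\lambda=\log\fp$. Then $\lambda\geq138$, so $10\log\lambda\leq\lambda/2$.
Also $10\log(2k)\leq\lambda/10$. Hence $10\log(2k\lambda)\leq\lambda$.

Cover $\Omega$ by at most $2k$ intervals $[a\lambda,(a+1)\lambda]$ with
$a\in\NN$. The interval with $a=0$ contributes at most
$\lambda\ll\log(k+1)$. Divide the others into two families according to the
parity of $a$. Each nonempty family consists of $r\leq2k$ intervals whose
left endpoints satisfy \eqref{eq:gaps}. By \eqref{eq:with-mean} and
Lemma~\ref{lem:mean-zero}, it contributes
$O(\log(2k\lambda))=O(\log(k+1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $I$ is nonempty. By \eqref{eq:bounded-gaps}, the
intervals $[\log w_n,\log w_{n+1}]$ with $n\in I$ lie in a union of at most
$5k$ unit intervals in $[0,\infty)$. Their interiors are disjoint. By
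\eqref{eq:depth-integral} and \eqref{eq:bounded-gaps}, the integral of $f$
over the interval of index $n$ is $\gg\varepsilon_n^2$. Now apply
Proposition~\ref{prop:integral}.
\end{proof}

\subsection{Counting the exceptions}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The solutions of \eqref{eq:exception} with $Q\leq q<2Q$ lie in an interval
of length $2Q^{-2}$ and are at least $(2Q)^{-2}$ apart. There are at most
nine of them. So $O(1/\varepsilon)$ solutions have $q<4^{1/\varepsilon}$.

Any other solution has $q^\varepsilon\geq4$, and by Legendre's criterion it
is a convergent $p_n/q_n$ with $n\geq1$. From \eqref{eq:excess} we get
$q_n^{\varepsilon_n}>q_n^\varepsilon/2\geq q_n^{\varepsilon/2}$, so
$\varepsilon_n>\varepsilon/2$. For any $k$ such solutions,
Theorem~\ref{thm:main} gives $k\varepsilon^2\ll\log(1+k)$. This implies
$k\ll\varepsilon^{-2}\log(2/\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
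By Theorem~\ref{thm:main}, the $j$th largest member of any finite subfamily
of the $\varepsilon_n$ is $O(\sqrt{\log(j+1)/j})$. This proves (i). For (ii),
apply the theorem with $k\leq1+\log\log Q$. For (iii), the Cauchy--Schwarz
inequality gives
\[
 \log\frac{w_n}{w_1}\leq\sum_{l=1}^{n-1}\varepsilon_l
 \leq\Bigl(n\sum_{l=1}^{n-1}\varepsilon_l^2\Bigr)^{1/2}\ll\sqrt{n\log n}.
\]
In (iv), the first $j$ solutions satisfy \eqref{eq:exception} with
$\varepsilon=(\log\log Q_j)^{-\theta}$. For large $j$,
Theorem~\ref{thm:count} gives
$j\ll(\log\log Q_j)^{2\theta}\log\log\log Q_j$. Hence
$(\log\log Q_j)/j\to\infty$, and the ratios $\log Q_{j+1}/\log Q_j$ cannot be
bounded.
\end{proof}

\begin{remark}\label{rem:log}
To prove $\sum\varepsilon_n^2<\infty$ by this method, one would have to
replace $O(\log\Lambda)$ by $O(1)$ in Proposition~\ref{prop:comparison}. One
obstacle is arithmetic. Our bound for the denominators of the logarithms
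costs about $S\Lambda$ per row, which is why $S$ has order $\tau/\Lambda$ in
\eqref{eq:sizes}. The number of rows then loses a factor $\Lambda$. We do
not know how to avoid this loss.
\end{remark}

\end{document}
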